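\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{subsec}[theorem]{}
\newenvironment{para}[1]{\begin{subsec}\textbf{#1.}}{\end{subsec}}
\newenvironment{myeq}{\stepcounter{theorem}\begin{equation}\tag{\thetheorem}}
  {\end{equation}\ignorespacesafterend}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\two}{\mathbf{2}}
\newcommand{\SO}{(\mathcal{S},\mathcal{O})}
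\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Spf}{\mathrm{Sp}^{\mathrm{fin}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ho}{ho}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\fmod}{mod}
\newcommand{\Extb}{\Ext_{F\text{-}F}}

\begin{document}

\title[Existence of models for triangulated categories]
{Postnikov Systems and the Existence of Models for Triangulated Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one elementary axiom forces a countable triangulated category to be
the homotopy category of a unique stable $\infty$-category. A countable
triangulated category has such a model if and only if it embeds in one satisfying
the axiom. The proof builds the Postnikov system of the model, with all of its
$k$-invariants, from the distinguished triangles. We also obtain models for the
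values of every countable stable derivator on finite posets, and for every small
triangulated subcategory of the base of a stable derivator on all posets. Finally,
we construct a stable derivator on finite posets whose base has no model.
\end{abstract}

\maketitle

\section*{Introduction}

A stable $\infty$-category, viewed as a simplicial category with object set $\cO$,
is the limit of its Postnikov tower. The bottom of the tower is the triangulated
homotopy category $F$, and the homotopy groups of the mapping spaces can be read
off from $F$. What remains is the sequence of $k$-invariants, which lie in the
$\SO$-cohomology of \cite{DKS}.

Blanc and Paoli \cite{BP1} ask for an algebraic description of the Postnikov
systems of simplicial categories. In \cite{BP1,BP2} they describe the relevant
cohomology groups by comonad resolutions of a given (higher) track category. In
the stable case one can ask for more. Given only a triangulated category, when can
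the tower be built at all? In other words, which triangulated categories have a
\emph{model}?

Some do not, by the examples of Muro, Schwede and Strickland \cite{MSS} and of
Rizzardo and Van den Bergh \cite{RV}. Most positive results concern the uniqueness
of a model which is already known to exist (see \cite{Sc,LO,CNS}). The closest
work on existence is due to Muro. Building on \cite{He,BD,BM}, he identified the
first obstructions for categories linear over a field \cite{Mu1}, and constructed
enhanced triangulations on Hom-finite categories with finitely many
indecomposables over a perfect field \cite{Mu2}.

We call a triangulated category $F$ \emph{deep} if it satisfies the following axiom.
\begin{enumerate}
\item[(D)] For any two objects $X$ and $Y$ there is a map $\alpha\colon V\to X$
such that $F(Y,V)=0$ and $\alpha^{*}\colon F(X,Y)\to F(V,Y)$ is injective.
\end{enumerate}
Our main result (Theorem \ref{tmain}) is that \emph{every deep triangulated
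category which is countable, or Hom-finite over a field, has a unique model}. It
follows that \emph{a countable triangulated category has a model if and only if it
is a full triangulated subcategory of a deep one} (Corollary \ref{cchar}). For a
deep category as in the theorem, each group containing a $k$-invariant is the
center of $F$, and the $k$-invariant is its unit (Corollary \ref{ckinv}). The proof
does not use the octahedral axiom, which is therefore a consequence of (D) and the
other axioms in these cases.

The same method applies to the question of whether a stable derivator (see
\cite{Gr}, and \cite{Ke} for the related towers) must come from a homotopy theory.
If $\DD$ is a stable derivator on finite posets with countable base, there is a
stable $\infty$-category $\cC$ with $\DD(I)\simeq\ho(\cC^{I})$ for all $I$
(Theorem \ref{tcount}). If $\DD$ is defined on all small posets, every small full
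triangulated subcategory of its base has a model (Theorem \ref{tbig}). On the other
hand, there is a stable derivator on finite posets, of cardinality $\aleph_{4}$,
whose base has no model (Theorem \ref{tcounter}). Thus the size hypothesis in the
main result cannot simply be dropped. We do not prove that the equivalences
$\DD(I)\simeq\ho(\cC^{I})$ are pseudonatural in $I$.

Earlier comparisons of this kind use diagrams of infinite shape. Renaudin
\cite{Re} treats derivators of small presentation, Arlin \cite{Ar} embeds small
$\infty$-categories in prederivators, and Kaledin \cite{Ka} proves a
representability theorem for families of categories over posets which satisfy
gluing axioms. The last of these is the nearest in spirit to Theorem \ref{tbig}.

The proof has two parts. We first show that (D) kills almost all of the cohomology
of the Freyd envelope of $F$. For this we rigidify diagrams by marking subobjects,
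an idea from the theory of modules with distinguished submodules \cite{Co}. As a
result Heller's invariant of the triangulation lifts to a periodicity class in
Hochschild cohomology, and we then construct the tower from this class. The passage
from Heller's invariant to Hochschild cohomology follows \cite{Mu1}, and
periodicity is used against obstructions in \cite{Mu2}. Viewing a stable
$\infty$-category as a one-parameter deformation of its homotopy category is
familiar from synthetic homotopy theory (see \cite{PP}).

\begin{para}{Notation and conventions}
Triangulated categories are essentially small, except for the values of the
derivator in Theorem \ref{tbig}, and we replace them by small equivalent ones. A
category is \emph{countable} if it is equivalent to one with countably many
morphisms. A triangulated category is \emph{Hom-finite} if it is linear over a
field and its morphism spaces are finite dimensional.

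We write $L$ for the inverse of the suspension, and display triangles as
$LZ\to X\to Y\to Z$. A \emph{model} for $F$ is a stable $\infty$-category $\cC$,
with an equivalence $\ho\cC\simeq F$ and a natural isomorphism $\Omega\cong L$
under which fiber sequences are distinguished. Sign conventions are absorbed in
this isomorphism. The model is \emph{unique} if any two are related by an
equivalence compatible with these identifications.

The $k$-fold suspension of a module spectrum $N$ is $N[k]$. The poset $\{0<1\}$ is
denoted by $\two$, and the one-point poset by $e$.
\end{para}

\begin{para}{Organization}
Section \ref{sprelim} recalls the Freyd envelope and the two cohomology theories we
need. Section \ref{svan} proves the vanishing theorem (Proposition \ref{pdeep}),
and Section \ref{sper} deduces periodicity. Section \ref{spost} constructs the
Postnikov system and proves the main theorem. Section \ref{sder} treats
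derivators, and Section \ref{sunc} gives the uncountable counterexample.
\end{para}

\section{Preliminaries}\label{sprelim}

Throughout, $F$ is a triangulated category with object set $\cO$. Here we relate
its Hochschild cohomology to the cohomology of its Freyd envelope.

\begin{para}{The Freyd envelope}\label{sfreyd}
Let $\cA=\fmod F$ be the category of finitely presented additive functors
$F^{\mathrm{op}}\to\mathrm{Ab}$, and identify $X\in F$ with $F(-,X)$. By \cite{Fr},
$\cA$ is abelian, the representables are projective and injective in $\cA$, and
every object is the image of a map of representables. Unrolling a triangle on that
map gives projective and injective resolutions by representables. The functor $L$
extends to an exact autoequivalence of $\cA$. For $t\in\ZZ$ set
\[
E^{q}_{t}(M,N)=\Ext^{q}(M,L^{t}N),
\]
and let $E^{\pr}_{t}\subseteq E^{0}_{t}$ consist of the maps which factor through a
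representable. If $F_{0}\subseteq F$ is a full triangulated subcategory, then
$\fmod F_{0}\to\fmod F$ is exact and fully faithful, and preserves these groups.

If $M$ is the cokernel of $g\colon Y\to Z$, a triangle $LZ\to X\to Y\to Z$ on $g$
gives an exact sequence
\[
0\to LM\to X\to Y\to Z\to M\to0 .
\]
Its class $\theta_{M}\in\Ext^{3}(M,LM)$ is well defined and natural in $M$, since
commuting squares extend to maps of triangles. This is Heller's invariant \cite{He}.
\end{para}

\begin{lemma}\label{lheller}
\textup{(a)} Composition with $\theta$ gives isomorphisms
$E^{q}_{t}\cong E^{q+3}_{t+1}$ for $q\geq1$, and an exact sequence
$0\to E^{\pr}_{t}\to E^{0}_{t}\to E^{3}_{t+1}\to0$.

\textup{(b)} If $0\to LM\to N\to Y\to Z\to M\to0$ is an exact sequence of additive
functors with class $\theta_{M}$, where $Y,Z\in F$, then $N$ is representable and
$LZ\to N\to Y\to Z$ is distinguished.
\end{lemma}

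\begin{proof}
Part (a) is dimension shifting, together with the injectivity of representables.
For (b), we have $\Ext^{3}(M,LM)\cong\Ext^{1}(\ker g,LM)$, so $N$ and $X$ are
isomorphic as extensions of $\ker g$ by $LM$.
\end{proof}

\begin{para}{Cohomology of categories}
Let $D\colon\cA^{\mathrm{op}}\times\cA\to\mathrm{Ab}$ be a functor, and let $K$ be
a simplicial set over the nerve of $\cA$. We write $H^{*}(K;D)$ for the cohomology
of the complex with $C^{p}=\prod_{\sigma\in K_{p}}D(\sigma_{0},\sigma_{p})$, where
$\sigma_{0}$ and $\sigma_{p}$ are the first and last vertices of $\sigma$. For the
nerve of a category this is Baues--Wirsching cohomology \cite{BW}, which is defined
more generally for natural systems of coefficients.

Let $K$ be a subcomplex of the nerve of $\cA$, and let $\eta\colon B\to B'$ be a map
of diagrams $\cM\to\cA$. We say that $K$ \emph{contains} $\eta$ if it contains the
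image of the nerve of $\cM\times\two$. In this case the prism operator shows that,
for every $x\in H^{p}(K;D)$,
\begin{myeq}\label{eprism}
\eta_{*}B^{*}x=\eta^{*}B'^{*}x\quad\text{in }H^{p}(\cM;D(B-,B'-)).
\end{myeq}
\end{para}

\begin{lemma}\label{lsub}
For every $K$ and $p$ there are a poset $\cM$ and a map from its nerve to $K$ which
is injective on $H^{p}(-;D)$ for all $D$. If $K$ is finite, then $\cM$ can be taken
finite.
\end{lemma}

\begin{proof}
Let $S$ be the category of simplices of $K$ of dimension at most $p$ and injective
simplicial operators, and let $\varepsilon$ be the last vertex map from its nerve
to $K$. For an $n$-cochain $b$ on $S$ and $\sigma\in K_{n}$, with $n\leq p$, put
\[
(rb)(\sigma)=\sum_{w}\operatorname{sgn}(w)\;
b\bigl(\sigma|\{w0\}\to\sigma|\{w0,w1\}\to\dots\to\sigma\bigr).
\]
Here $w$ runs over the permutations of $\{0,\dots,n\}$, and each term is pushed
into $D(\sigma_{0},\sigma_{n})$. This is barycentric subdivision, so it commutes
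with coboundaries. If $c$ is a normalized cochain on $K$, then
$r\varepsilon^{*}c=c$, since each term with $w\neq1$ is evaluated on a degenerate
simplex. Hence $\varepsilon^{*}$ is injective on $H^{p}$.

The nondegenerate simplices of the nerve of $S$ have distinct vertices, so those of
dimension at most $p$ form a poset $\cM$. The same formula, applied to
nondegenerate simplices only, shows that $\cM\to S$ is injective on $H^{p}$.
\end{proof}

\begin{para}{Spectral categories}\label{sspec}
A \emph{spectral category} is an algebra in the monoidal $\infty$-category of
$\cO\times\cO$ matrices of spectra. We regard $F$ as a discrete one, and $L^{t}$ as
the $F$-bimodule $F(-,L^{t}-)$. A \emph{thickening} of $F$ is a connective spectral
category $R$ with an identification $\pi_{0}R=F$. We put
\[
C(R)=F\otimes_{R}F .
\]
For a discrete $F$-bimodule $M$, the (topological) Hochschild cohomology of $R$ is
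\[
\HH^{k}(R;M)=\Ext^{k}_{R\text{-}R}(R,M)=\Extb^{k}(C(R),M).
\]
We use the following form of the theory of square-zero extensions (see
\cite[\S7.4.1]{Lu} and \cite{DS}). For $k\geq3$, a class $y\in\HH^{k}(R;M)$
determines a map of thickenings $R^{y}\to R$, with fiber $M[k-2]$, such that:
\begin{enumerate}
\item[(a)] a map of thickenings $R'\to R$ lifts to $R^{y}$ if and only if $y$ pulls
back to zero in $\HH^{k}(R';M)$;
\item[(b)] the fiber of $R\otimes_{R^{y}}R\to R$ has lowest homotopy group $M$, in
degree $k-1$, and the resulting boundary map $R\to M[k]$ is $y$.
\end{enumerate}

The representable right $R$-modules form an additive $\infty$-category $\cC$ with
$\ho\cC=F$. Bimodules are the same as colimit-preserving endofunctors of right
modules, or as additive functors from $\cC$ to right modules. Hence $\HH^{k}(R;M)$
is also the Hochschild--Mitchell cohomology of the simplicial category $\cC$. For
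$k\geq2$ this is its $\SO$-cohomology in degree $k-1$ (see \cite{DK,HNP}). This last
identification is used only to interpret Corollary \ref{ckinv}.
\end{para}

\begin{lemma}\label{lss}
For a connective $F$-bimodule $C$ there is a first quadrant spectral sequence
\[
H^{p}\bigl(\cA;\Ext^{q}(-\otimes_{F}C,\,L^{t}-)\bigr)\ \Longrightarrow\
\Extb^{p+q}(C,L^{t}),
\]
whose edge map is evaluation on the objects of $\cA$.
\end{lemma}

\begin{proof}
The abutment is given by natural transformations from $-\otimes_{F}C$ to $L^{t}$,
as functors from $F$ to right $F$-module spectra. Every connective module is the
colimit of the representables over it, and $-\otimes_{F}C$ preserves colimits. So
on $\cA$ this functor is the left Kan extension of its restriction to $F$, and we
may compute the transformations over $\cA$ instead. Now filter by the skeleta of
the nerve of $\cA$.
\end{proof}

\section{Cohomology of the Freyd envelope}\label{svan}

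The aim of this section is to show that a deep category which is countable or
Hom-finite has the following property.

\begin{definition}\label{dunob}
The category $F$ is \emph{unobstructed} if, for all $t$, we have
$H^{p}(\cA;E^{0}_{t})=0$ for $p\geq2$, and $H^{p}(\cA;D)=0$ for $p\geq0$ when $D$ is
$E^{1}_{t}$, $E^{2}_{t}$ or $E^{\pr}_{t}$.
\end{definition}

From now on $D$ denotes one of $E^{0}_{t}$, $E^{1}_{t}$, $E^{2}_{t}$ and
$E^{\pr}_{t}$. We write the actions of morphisms on $D$ as compositions.

\begin{para}{Marks}\label{smarks}
Let $\cM$ be a poset with a greatest element, and let $B\colon\cM\to\cA$ be a
diagram with structure maps $b_{nm}\colon B(n)\to B(m)$. Assume that
$\bigoplus_{n}B(n)$ exists, and define a new diagram
\[
U(m)=B(m)\oplus\bigoplus_{n\in\cM}B(n),
\]
in which the second summand is constant. Let $j$ and $q$ be the inclusion and
projection for the first summand, and $j_{n}$ and $q_{n}$ those for the constant
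summand $B(n)$.

A \emph{mark} based at $n\in\cM$ is a pair $(a,p)$, where $a\colon P\to U(n)$ is a
map in $\cA$ and $p\colon U\to Q$ is a map of diagrams on $\{m\geq n\}$, with
$pa=0$. We also write $a$ for the composite $P\to U(m)$ when $m\geq n$. We use the
following marks.
\begin{enumerate}
\item[(i)] For each $n<n'$, three marks based at $n'$:
\[
(j_{n},\,q_{n'}),\qquad(j_{n'},\,q_{n}),\qquad
(j_{n}+j_{n'}b_{nn'},\ q_{n'}-b_{nn'}q_{n}).
\]
\item[(ii)] For each $n$, three marks based at $n$:
\[
(j_{n},\,q),\qquad(j,\,q_{n}),\qquad(j_{n}+j,\ q-b_{nm}q_{n}).
\]
\end{enumerate}
We index them by $i$, writing $a_{i}\colon P_{i}\to U(n_{i})$ and
$p_{i}\colon U\to Q_{i}$.
\end{para}

\begin{lemma}\label{lmark}
Suppose given a quotient diagram $\eta\colon U\to\bar U$, quotients $\bar P_{i}$ of
$P_{i}$, and quotients $\bar Q_{i}(m)$ of $Q_{i}(m)$ for $m\geq n_{i}$. Assume that
$a_{i}$ and $p_{i}$ induce maps $\bar P_{i}\to\bar U(m)\to\bar Q_{i}(m)$, and that
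\begin{enumerate}
\item[(a)] $D(U(m),U(m'))\to D(U(m),\bar U(m'))$ is bijective for $m\leq m'$;
\item[(b)] $D(P_{i},Q_{i}(m))\to D(P_{i},\bar Q_{i}(m))$ is injective for
$m\geq n_{i}$;
\item[(c)] $D(\bar P_{i},\bar Q_{i}(m))=0$ for $m\geq n_{i}$.
\end{enumerate}
If $K$ contains $j$ and $\eta$, then $B^{*}x=0$ for all $x\in H^{s}(K;D)$ with
$s\geq1$.
\end{lemma}

\begin{proof}
For $m\leq m'$, let $D^{\sharp}(m,m')$ consist of those
$\varphi\in D(U(m),U(m'))$ with $p_{i}\varphi a_{i}=0$ whenever $n_{i}\leq m$. This
is a natural system on $\cM$. By (a) there is a map of natural systems
\[
r=\eta_{*}^{-1}\eta^{*}\colon D(\bar U-,\bar U-)\to D(U-,U-).
\]
If $\varphi=r(\psi)$ and $n_{i}\leq m$, the image of $p_{i}\varphi a_{i}$ in
$D(P_{i},\bar Q_{i}(m'))$ comes from $D(\bar P_{i},\bar Q_{i}(m'))$. So $r$ lands
in $D^{\sharp}$, by (b) and (c).

By \eqref{eprism}, $U^{*}x=r_{*}\bar U^{*}x$, and $B^{*}x$ is the image of $U^{*}x$
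under $\varphi\mapsto q\varphi j$. It therefore suffices to show that this last
map, restricted to $D^{\sharp}$, is zero on cohomology in positive degrees.

Let $\varphi\in D^{\sharp}(m,m')$, and put $z_{n}=q_{n}\varphi j_{n}$. The marks
(i) give $z_{n'}b_{nn'}=b_{nn'}z_{n}$ for $n<n'\leq m$. The marks (ii) with $n=m$
give $q\varphi j=b_{mm'}z_{m}$. Thus our map factors through the natural system
\[
(m\leq m')\ \longmapsto\ Z(m)=
\{(z_{n})_{n\leq m}\ :\ z_{n'}b_{nn'}=b_{nn'}z_{n}\}.
\]
The cohomology of this system is the derived limit of $Z$ over
$\cM^{\mathrm{op}}$. It vanishes in positive degrees because $\cM^{\mathrm{op}}$
has an initial object.
\end{proof}

Axiom (D) supplies the required quotients.

\begin{lemma}\label{lmarker}
Let $F$ be deep, let $P\in\cA$, and let $\cN$ be a finite set of objects of $\cA$.
There is a subobject $W\subseteq P$ such that, for every $N\in\cN$:
\begin{enumerate}
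\item[(a)] $D(N,Q)\to D(N,Q/fW)$ is bijective for every map $f\colon W\to Q$;
\item[(b)] $D(P/W,N)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose representable projective resolutions of $L^{-t}N$ and $L^{-t-1}N$, and a
representable injective resolution of $L^{t}N$, for each $N\in\cN$. Let $Y$ be the
sum of all their terms of degree at most $4$. Choose an epimorphism $X\to P$ with
$X\in F$, take $\alpha\colon V\to X$ as in (D), and let $W$ be the image of $V$ in
$P$.

Any quotient $fW$ of $V$ vanishes on $Y$. So $E^{q}_{s}(N,fW)=0$ for $q\leq4$ and
$s\in\{t,t+1\}$. This proves (a) for $E^{q}_{s}$ with $q\leq3$, and hence for
$E^{\pr}_{t}$ by Lemma \ref{lheller}(a).

A map $P/W\to Y$ gives a map $X\to Y$ killed by $\alpha$, so it is zero. Thus
$E^{q}_{t}(P/W,N)=0$ for $q\leq4$, which proves (b).
\end{proof}

\begin{lemma}\label{lzero}
Let $F$ be deep, let $D$ be $E^{1}_{t}$, $E^{2}_{t}$ or $E^{\pr}_{t}$, and let
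$M\in\cA$. There is a monomorphism $\iota\colon W\to M$ such that $D(W,W)=0$ and
$\iota^{*}\colon D(M,M)\to D(W,M)$ is injective. In particular, every $0$-cocycle on
a subcomplex containing $\iota$ vanishes at $M$.
\end{lemma}

\begin{proof}
Write $M$ as the image of $f\colon X\to Y$. Apply (D) to $X$ and to the sum of
$L^{-t}Y$, $L^{1-t}Y$ and the first three terms of an injective resolution of
$L^{t}M$. Let $W$ be the image of $f\alpha\colon V\to Y$. As above,
$E^{q}_{t}(M/W,M)=0$ for $q\leq2$, so $\iota^{*}$ is injective.

A triangle $LY\to Z\to V\to Y$ gives a projective resolution
$\dots\to LY\to Z\to V$ of $W$. Since $F(LY,L^{t}V)=0$, there are no nonzero maps
$LY\to L^{t}W$, so $E^{2}_{t}(W,W)=0$. For the same reason every map
$Z\to L^{t}V$ extends over $V$. The same then holds for maps $Z\to L^{t}W$, so
$E^{1}_{t}(W,W)=0$. Finally, an element of $E^{\pr}_{t}(W,W)$ factors as
$W\to Y\to L^{t}V\to L^{t}W$, and the middle map is zero.
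\end{proof}

\begin{proposition}\label{pdeep}
A deep triangulated category which is countable or Hom-finite is unobstructed.
\end{proposition}

\begin{proof}
Let $K$ be a finite subcomplex of the nerve of $\cA$, and let $s\geq1$. We claim
that $H^{s}(K';D)\to H^{s}(K;D)$ is zero for some finite $K'\supseteq K$.

Choose a finite poset over $K$ as in Lemma \ref{lsub}, and adjoin a greatest
element with value $0$. This gives a diagram $B\colon\cM\to\cA$ with finitely many
marks, which we number $1,\dots,r$. We choose $W_{i}\subseteq P_{i}$ in order, by
Lemma \ref{lmarker}. At step $i$ we take $\cN$ to consist of all $U(m)$, all
$P_{k}$, the objects $P_{k}/W_{k}$ for $k<i$, and the objects
\[
Q'_{i}(m)=Q_{i}(m)\Big/\sum_{k<i,\ n_{k}\leq m}p_{i}a_{k}W_{k}\qquad(m\geq n_{i}).
\]
Now put $\bar P_{i}=P_{i}/W_{i}$ and
\[
\bar U(m)=U(m)\Big/\sum_{n_{k}\leq m}a_{k}W_{k},\qquad
\bar Q_{i}(m)=Q_{i}(m)\Big/\sum_{n_{k}\leq m}p_{i}a_{k}W_{k}.
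\]
Conditions (a) and (b) of Lemma \ref{lmark} follow from Lemma \ref{lmarker}(a),
applied once for each $k$. Since $p_{i}a_{i}=0$, the object $\bar Q_{i}(m)$ is
obtained from $Q'_{i}(m)$ by dividing out images of the $W_{k}$ with $k>i$. Hence
\[
D(\bar P_{i},\bar Q_{i}(m))\cong D(\bar P_{i},Q'_{i}(m))=0,
\]
which is (c). The claim follows from Lemmas \ref{lsub} and \ref{lmark}.

Thus the inverse system $\{H^{s}(K;D)\}$, indexed by the finite subcomplexes, is
pro-zero for $s\geq1$. By Lemma \ref{lzero} it is also pro-zero for $s=0$, unless
$D=E^{0}_{t}$. If $F$ is countable, so is $\cA$, and we conclude by the Milnor
sequence
\begin{myeq}\label{emilnor}
0\to{\lim}^{1}H^{s-1}(K_{n};D)\to H^{s}(\cA;D)\to\lim H^{s}(K_{n};D)\to0
\end{myeq}
for an exhausting sequence $(K_{n})$. If $F$ is Hom-finite, the groups $C^{s}(K;D)$
are finite dimensional vector spaces. Cofiltered limits of these are exact, so
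$H^{s}(\cA;D)=\lim_{K}H^{s}(K;D)$, and we conclude again.
\end{proof}

\begin{examples}\label{exdeep}
(a) The homotopy category of torsion finite spectra is deep. Indeed, there are no
essential maps from a shift of $H\ZZ/p$ to a finite spectrum \cite{Li}, so
$[X,Y]\cong[\tau_{>r}X,Y]$ for every $r$. This finite group is the limit of the
finite groups $[V,Y]$, as $V$ runs over finite $r$-connected skeleta of
$\tau_{>r}X$. It therefore injects into one of them, and $[Y,V]=0$ if $r$ is large.

(b) Let $\Lambda=k[x_{1},x_{2},\dots]$ be a graded polynomial ring over a
commutative ring $k$, with positive degrees $|x_{i}|\to\infty$. Suppose that
$\Lambda$ acts centrally on $F$, and that each graded module $F(\Sigma^{*}X,Y)$ is
finitely presented. Then (D) holds with
$\alpha=x_{i}\colon\Sigma^{|x_{i}|}X\to X$ for large $i$.
\end{examples}

\section{Periodicity}\label{sper}

We now lift Heller's invariant to Hochschild cohomology. For a class
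$m\in\HH^{3}(F;L)$, let $C_{m}$ denote the fiber of $m\colon F\to L[3]$, and let
$m_{M}\in\Ext^{3}(M,LM)$ be the value of $m$ at $M\in\cA$.

\begin{theorem}\label{tper}
Let $F$ be unobstructed.
\begin{enumerate}
\item[(a)] There is a unique $m\in\HH^{3}(F;L)$ with $m_{M}=\theta_{M}$ for all
$M\in\cA$.
\item[(b)] $\Extb^{s}(C_{m},L^{t})=0$ for all $s\geq2$ and all $t$.
\item[(c)] Multiplication by $m$ is an isomorphism
$\HH^{s}(F;L^{t})\to\HH^{s+3}(F;L^{t+1})$ for all $s\geq0$ and all $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $C=F$ and $t=1$ in Lemma \ref{lss}. The groups $H^{p}(\cA;E^{q}_{1})$ with
$q\leq2$ and $p+q\in\{3,4\}$ vanish. So the edge map
$\HH^{3}(F;L)\to H^{0}(\cA;E^{3}_{1})$ is bijective, which proves (a).

Next take $C=C_{m}$, so that $M\otimes_{F}C$ is the fiber of $\theta_{M}$. By
Lemma \ref{lheller}(a), the coefficient system $\Ext^{q}(-\otimes_{F}C,L^{t}-)$ is
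$E^{q}_{t}$ for $q=0,1$. It is an extension of $E^{\pr}_{t-1}$ by $E^{2}_{t}$ for
$q=2$, and it vanishes for $q\geq3$. Only the row $q=0$ of the spectral sequence is
therefore nonzero, and
\[
\Extb^{s}(C_{m},L^{t})\cong H^{s}(\cA;E^{0}_{t}).
\]
This proves (b). Part (c) follows from the long exact sequence of
$C_{m}\to F\to L[3]$.
\end{proof}

\section{The Postnikov system of the model}\label{spost}

We shall find a thickening $R$ with $C(R)\simeq C_{m}$, by killing the higher
homotopy groups of $C(R)$ one at a time. The representable modules over it will be
the model.

\begin{para}{Modules over a thickening}
For a thickening $R$ and $Z\in\cO$, put $R_{Z}=R(-,Z)$ and $I_{Z}=\tau_{\geq1}R_{Z}$.
We use the Hurewicz theorem: a bounded below right module $N$ has the same lowest
homotopy group as $N\otimes_{R}F$, in the same degree. In particular, if
$N\otimes_{R}F$ is the discrete representable module $X$, then $N\simeq R_{X}$.

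Tensoring the cofiber sequence $I_{Z}\to R_{Z}\to Z$ with $F$ gives $\pi_{0}C(R)=F$,
$\pi_{1}C(R)=0$ and
\begin{myeq}\label{etor}
\pi_{s+1}C(R)(-,Z)\cong\pi_{s}(I_{Z}\otimes_{R}F)\qquad(s\geq1).
\end{myeq}
Thus $\pi_{2}C(R)\cong\pi_{1}R$. An isomorphism $\pi_{1}R\cong L$ determines maps
\[
\rho_{Z}\colon R_{LZ}[1]\to I_{Z}
\]
which are bijective on $\pi_{1}$, and natural in $Z$ up to homotopy.
\end{para}

\begin{lemma}\label{lrho}
Let $n\geq1$, and suppose that $\pi_{1}R\cong L$ and $\pi_{s}C(R)=0$ for
$3\leq s\leq n+2$. Then $\rho_{Z}$ is bijective on $\pi_{s}$ for $s\leq n$, so that
$\pi_{s}R\cong L^{s}$ in this range. If $R$ is $n$-truncated, then
$\pi_{n+3}C(R)\cong L^{n+1}$ as a bimodule.
\end{lemma}

\begin{proof}
Let $N_{Z}$ be the cofiber of $\rho_{Z}$. By \eqref{etor}, $N_{Z}\otimes_{R}F$ has
no homotopy below degree $n+2$, and in that degree its homotopy is
$\pi_{n+3}C(R)(-,Z)$. The same holds for $N_{Z}$, by the Hurewicz theorem. This
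proves the first statement.

If $R$ is $n$-truncated, the boundary map $\pi_{n+2}N_{Z}\to\pi_{n}R_{LZ}$ is
bijective, and $\pi_{n}R_{LZ}\cong L^{n+1}Z$. These identifications commute with
any map of cofibers induced by a morphism $Z\to Z'$, so they are natural in $Z$.
\end{proof}

\begin{lemma}\label{lkill}
Let $y\in\HH^{k}(R;M)$, with $k\geq3$, and let $\Phi$ be the fiber of
$C(R^{y})\to C(R)$. Then $\tau_{\leq k}\Phi\simeq M[k-1]$, and the resulting
boundary map $C(R)\to M[k]$ is $y$.
\end{lemma}

\begin{proof}
By \S\ref{sspec}(b), we need only check that $\pi_{k}\Phi=0$. We have
$\Phi=F\otimes_{R}G$, where $G$ is the fiber of $R\otimes_{R^{y}}F\to F$. As a left
$R^{y}$-module,
\[
G\simeq(M\otimes_{R^{y}}F)[k-1]\simeq(M\otimes_{F}C(R^{y}))[k-1].
\]
Since $\pi_{1}C(R^{y})=0$, we get $\tau_{\leq k}G\simeq M[k-1]$. Therefore
$\pi_{k}\Phi\cong\pi_{1}(C(R)\otimes_{F}M)=0$.
\end{proof}

\begin{lemma}\label{lfib}
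Suppose that $C(R)\simeq C_{m}$ over $F$. Let $g\colon R_{Y}\to R_{Z}$ be a map, let
$M$ be the cokernel of $\pi_{0}g$, and let $K$ be the connective cover of the fiber
of $g$. Then $K\otimes_{R}F$ is discrete, and there is an exact sequence
\[
0\to LM\to\pi_{0}K\to Y\to Z\to M\to0 ,
\]
natural in $g$, whose class is $m_{M}$.
\end{lemma}

\begin{proof}
If $N$ is the cofiber of $g$, there is a cofiber sequence $K[1]\to N\to M$. Tensor
it with $F$. The middle term becomes the complex $Y\to Z$. The last becomes
$M\otimes_{F}C_{m}$, which has $\pi_{0}=M$, $\pi_{2}=LM$ and no other homotopy.
Hence $K\otimes_{R}F$ is the discrete module $\pi_{0}K$, and $M\otimes_{F}C_{m}$ is
the complex $\pi_{0}K\to Y\to Z$.

This gives the exact sequence. Its class is the $k$-invariant $m_{M}$ of the
complex, up to a universal sign, which we absorb in the map $LM\to\pi_{0}K$.
\end{proof}

The next statement applies to every triangulated category.

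\begin{theorem}\label{texist}
Let $m\in\HH^{3}(F;L)$ satisfy $m_{M}=\theta_{M}$ for all $M\in\cA$. If
\[
\Extb^{n+4}(C_{m},L^{n+1})=0\qquad\text{for all }n\geq1,
\]
then $F$ has a model.
\end{theorem}

\begin{proof}
We construct $n$-truncated thickenings $R^{(n)}$ with
$\tau_{\leq n+2}C(R^{(n)})\simeq C_{m}$. By Lemma \ref{lkill}, we can take
$R^{(1)}$ to be the extension of $R^{(0)}=F$ determined by $y_{0}=m$.

Given $R^{(n)}$, Lemma \ref{lrho} shows that $\tau_{\leq n+3}C(R^{(n)})$ is an
extension of $C_{m}$ by $L^{n+1}[n+3]$. By hypothesis it splits. So there is a class
\[
y_{n}\colon C(R^{(n)})\to L^{n+1}[n+3]
\]
which is the identity on $\pi_{n+3}$. Let $R^{(n+1)}$ be the extension determined by
$y_{n}$. By Lemma \ref{lkill}, $\pi_{n+3}C(R^{(n+1)})=0$ and the lower homotopy
groups are unchanged. This completes the induction.

The limit $R$ of this tower has $\tau_{\leq n}R=R^{(n)}$, so $C(R)\simeq C_{m}$. Let
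$\cC$ be the $\infty$-category of representable right $R$-modules, so that
$\ho\cC=F$. By the Hurewicz theorem, $\cC$ is closed under finite sums. By Lemmas
\ref{lfib} and \ref{lheller}(b) and the Hurewicz theorem, it is closed under fibers
taken in connective modules. Thus $\cC$ is pointed and has finite limits.

The case $Y=0$ of Lemma \ref{lfib} gives a natural isomorphism $L\cong\Omega$ on
$\ho\cC$. So $\Omega$ is an equivalence on the homotopy category. It preserves
finite limits, and $\pi_{s}\Map(X,Z)=\pi_{0}\Map(X,\Omega^{s}Z)$, so it is an
equivalence of $\cC$. Hence $\cC$ is stable \cite[Corollary 1.4.2.27]{Lu}.

Finally, apply the naturality in Lemma \ref{lfib} to the map of arrows
$(0\to R_{Z})\to(R_{Y}\to R_{Z})$. It shows that $LM\to\pi_{0}K$ is induced by
$LZ\cong\Omega Z\to K$. By Lemma \ref{lheller}(b), the fiber sequence
$\Omega Z\to K\to Y\to Z$ is distinguished in $F$.
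\end{proof}

\begin{theorem}\label{tmain}
Every unobstructed triangulated category has a unique model. In particular, every
deep triangulated category which is countable or Hom-finite has a unique model.
\end{theorem}

\begin{proof}
By Proposition \ref{pdeep} it suffices to prove the first statement. Existence
follows from Theorems \ref{tper} and \ref{texist}. Let $R=\lim R^{(n)}$ be the
thickening constructed there.

Let $\cC'$ be any model. The connective covers of its mapping spectra form a
thickening $R'$, whose representable modules form an $\infty$-category equivalent to
$\cC'$. Since $\tau_{\geq1}R'_{Z}\simeq R'_{\Omega Z}[1]$, formula \eqref{etor}
shows that $C(R')$ has homotopy only in degrees $0$ and $2$. Thus
$C(R')\simeq C_{m'}$ for some $m'$. We choose the identification of $\pi_{2}C(R')$
with $L$ so that the case $Y=0$ of Lemma \ref{lfib} yields the given isomorphism
$L\cong\Omega$. As fiber sequences in $\cC'$ are distinguished, that lemma gives
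$m'_{M}=\theta_{M}$ for all $M$. Hence $m'=m$, by Theorem \ref{tper}(a).

The obstruction to lifting a map $R'\to R^{(n)}$ to $R^{(n+1)}$ lies in
\[
\HH^{n+3}(R';L^{n+1})=\Extb^{n+3}(C_{m},L^{n+1})=0 .
\]
So there is a map $R'\to R$ over $F$. On $\pi_{2}C(-)$ it induces an endomorphism
$z$ of $L$ with $zm=m$, and $z=1$ by Theorem \ref{tper}(c). Thus our map is the
identity on $\pi_{0}=F$ and on $\pi_{1}=L$. For both thickenings the maps $\rho_{Z}$
are equivalences, by Lemma \ref{lrho}. By induction, $R'\to R$ is therefore
bijective on all homotopy groups, and it gives the required equivalence of models.
\end{proof}

\begin{corollary}\label{ckinv}
Let $F$ be unobstructed, and regard its model $\cC$ as a simplicial category with
object set $\cO$. For every $n\geq0$ there is an isomorphism
\[
H^{n+2}_{\mathrm{SO}}(P^{n}\cC;\pi_{n+1}\cC)\cong\operatorname{End}(\mathrm{Id}_{F})
\]
taking the $k$-invariant of $P^{n+1}\cC\to P^{n}\cC$ to $1$.
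\end{corollary}

\begin{proof}
By \S\ref{sspec} the group is $\HH^{n+3}(R^{(n)};L^{n+1})$, and the $k$-invariant is
$y_{n}$. For $n=0$ use Theorem \ref{tper}(c). For $n\geq1$, Theorem \ref{tper}(b)
shows that passing to $\pi_{n+3}$ identifies this group with the endomorphisms of
the invertible bimodule $L^{n+1}$.
\end{proof}

\section{Derivators}\label{sder}

We now apply Theorem \ref{tmain} to categories which need not be deep themselves,
by embedding them in categories of coherent diagrams.

\begin{para}{Stable derivators}
A \emph{stable derivator} will mean a strong stable derivator in the sense of
\cite{Gr}, defined either on finite posets or on all small posets. Its \emph{base}
is $\DD(e)$. We use the following standard facts. Each $\DD(I)$ is triangulated,
restrictions and Kan extensions are exact, and $\DD(I\times-)$ is again a stable
derivator. Kan extensions along full inclusions are fully faithful. For $i\in I$,
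the left adjoint $i_{!}$ of evaluation at $i$ takes $X$ to a diagram with value $X$
at each $i'\geq i$, and $0$ elsewhere.

In particular, the constant diagram functor $c=0_{!}\colon\DD(e)\to\DD(\two)$ is
fully faithful. Iterating it, we define
\[
\widehat\DD=\operatorname*{colim}_{n}\DD(\two^{n}).
\]
\end{para}

\begin{lemma}\label{lhull}
The triangulated category $\widehat\DD$ is deep. It is countable if $\DD(e)$ is.
\end{lemma}

\begin{proof}
After replacing $\DD$ by $\DD(\two^{n}\times-)$, it suffices to check (D) for
objects $cX$ and $cY$, with $X,Y\in\DD(e)$. Take $\alpha$ to be the counit
$1_{!}X\to cX$. Then $\Hom(cY,1_{!}X)=0$, and $\alpha^{*}$ is the identification of
$\Hom(cX,cY)$ and $\Hom(1_{!}X,cY)$ with $\Hom(X,Y)$.

Every object of $\DD(\two)$ is the cone of a map $1_{!}X\to cY$. So $\DD(\two)$ is
countable if $\DD(e)$ is.
\end{proof}

\begin{corollary}\label{cchar}
A countable triangulated category $F$ has a model if and only if it is a full
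triangulated subcategory of a deep triangulated category.
\end{corollary}

\begin{proof}
If $\cC$ is a model, apply Lemma \ref{lhull} to the derivator $I\mapsto\ho(\cC^{I})$.

Conversely, let $F\subseteq F'$ with $F'$ deep. The axioms of a triangulated
category and (D) are first order. So there is a countable deep subcategory $F''$ of
$F'$, not necessarily full, which contains $F$. Then $F$ is full in $F''$, and the
objects of $F$ span a stable subcategory of the model of $F''$.
\end{proof}

\begin{theorem}\label{tcount}
\textup{(a)} If $\DD$ is a stable derivator on finite posets with countable base,
there is a stable $\infty$-category $\cC$ with exact equivalences
$\DD(I)\simeq\ho(\cC^{I})$ for all finite posets $I$.

\textup{(b)} Two stable $\infty$-categories with countable homotopy categories are
equivalent if their derivators on finite posets are equivalent.
\end{theorem}

\begin{proof}
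(a) Let $\cC_{n}$ be the full subcategory of the model of $\widehat\DD$ spanned by
$\DD(\two^{n})$, and put $\cC=\cC_{0}$. The inclusion $\cC_{n}\to\cC_{n+1}$ has both
adjoints on homotopy categories, namely evaluation at $1$ and at $0$. By stability
these are adjoints at the level of $\infty$-categories.

The composite of the counit and unit, $cZ_{0}\to Z\to cZ_{1}$, thus defines an exact
functor $\cC_{n+1}\to\cC_{n}^{\two}$. It takes $cX$ to the identity of $X$, and
$1_{!}X$ to $0\to X$. These objects generate both sides, and on both sides they
corepresent maps from $X$ to $Z_{0}$ and to $Z_{1}$. So the functor is an
equivalence. By induction $\DD(\two^{n})\simeq\ho(\cC^{\two^{n}})$, compatibly with
evaluation at each vertex $v$, and hence with each $v_{!}$.

A finite poset $I$ embeds fully in some $\two^{n}$. The objects $v_{!}X$ with
$v\in I$ generate $\DD(I)$ as a triangulated category, as one sees by repeatedly
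coning off $v_{!}Z_{v}\to Z$ for $v$ minimal in the support of $Z$. So left Kan
extension identifies $\DD(I)$ with the triangulated subcategory of $\DD(\two^{n})$
which they generate. The same holds for $\ho(\cC^{I})$.

(b) If $\cC$ and $\cC'$ have the same derivator $\DD$, then
$\operatorname{colim}_{n}\cC^{\two^{n}}$ and $\operatorname{colim}_{n}\cC'^{\,\two^{n}}$
are both models for $\widehat\DD$. The equivalence given by Theorem \ref{tmain}
restricts to $\cC\simeq\cC'$.
\end{proof}

With infinite diagrams we can impose all the marks at once, and no countability is
needed.

\begin{theorem}\label{tbig}
A small triangulated category $F_{0}$ has a model if and only if it is a full
triangulated subcategory of the base of a stable derivator on all small posets.
\end{theorem}

\begin{proof}
A model embeds in its ind-completion, which defines such a derivator. Conversely,
let $F_{0}\subseteq T=\DD(e)$. The category $\fmod T$ has small coproducts, and
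$T\to\fmod T$ preserves them. For each $s\geq1$, apply Lemma \ref{lsub} to the whole
nerve of $\fmod F_{0}$, adjoin a greatest element with value $0$, and form $U$ and
its marks in $\fmod T$ as in \S\ref{smarks}.

Let $J$ be the poset with a least element $0$ and one further element $i$ for each
of these marks (for all $s$), the latter being pairwise incomparable. Embed $T$ in
$\DD(J)$ by $0_{!}$. For $X,Y\in T$, the counit $i_{!}X\to X$ satisfies
\begin{myeq}\label{estar}
\Hom(Y,i_{!}X)=0\qquad\text{and}\qquad\Hom(X,Y)\cong\Hom(i_{!}X,Y).
\end{myeq}
Fix $s$, and choose epimorphisms $X_{i}\to P_{i}$ with $X_{i}\in T$. In
$\fmod\DD(J)$, let $\bar P_{i}$, $\bar U(m)$ and $\bar Q_{i}(m)$ be the cokernels of
\[
i_{!}X_{i}\to P_{i},\qquad
\bigoplus_{n_{k}\leq m}k_{!}X_{k}\to U(m),\qquad
\bigoplus_{n_{k}\leq m,\ k\neq i}k_{!}X_{k}\to Q_{i}(m),
\]
where the last two maps are induced by the $a_{k}$ and the $p_{i}a_{k}$. Both
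$a_{i}$ and $p_{i}$ descend to these quotients, since $p_{i}a_{i}=0$.

We check the conditions of Lemma \ref{lmark}, arguing as in Lemma \ref{lmarker}.
The two sums vanish at $0\in J$, so they receive no nonzero maps from $T$. This
gives (a) and (b). The second sum also vanishes at $i$. It therefore receives no
nonzero maps from the triangulated subcategory generated by $T$ and $i_{!}T$, which
contains a projective resolution of $\bar P_{i}$. Hence
$D(\bar P_{i},\bar Q_{i}(m))\cong D(\bar P_{i},Q_{i}(m))$. This group is zero,
because $Q_{i}(m)$ has an injective resolution in $T$, and
$\Hom(\bar P_{i},Y)=0$ for $Y\in T$ by \eqref{estar}. This gives (c). By
\eqref{estar}, the proof of Lemma \ref{lzero} also applies to each
$M\in\fmod F_{0}$, with $V=i_{!}X$ for any $i$.

We have used only a set of objects. So there is a small full triangulated
subcategory $F_{1}\subseteq\DD(J)$, containing $F_{0}$, such that
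\[
H^{s}(\fmod F_{1};D)\to H^{s}(\fmod F_{0};D)
\]
is zero for all $s\geq1$, and also for $s=0$ unless $D=E^{0}_{t}$. Repeating this
with $\DD(J\times-)$ gives a sequence $F_{0}\subseteq F_{1}\subseteq\cdots$. Its
union is unobstructed, by \eqref{emilnor} with $K_{n}$ the nerve of $\fmod F_{n}$.
So the union has a model, and hence so does $F_{0}$.
\end{proof}

\section{The uncountable case}\label{sunc}

We end by showing that Theorem \ref{tcount}(a) fails without countability. The
example is a category of families of finite spectra over a locally profinite space,
twisted by a gerbe of signs. Nonzero cup products on such spaces were studied by
Aoki \cite{Ao}; we need a particular one.

\begin{para}{The base space}
Let $\Gamma$ be a totally ordered set of cardinality $\aleph_{4}$. Give
$\widetilde X=\{0,1,-1\}^{\Gamma}\setminus\{0\}$ the product topology, let $X$ be its
quotient by $x\mapsto-x$, and let $w\in H^{1}(X;\ZZ/2)$ be the class of this double
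cover in sheaf cohomology.

The compact open sets $U_{\alpha}=\{x_{\alpha}\neq0\}$ cover $X$. Their finite
intersections are profinite, hence acyclic, so the ordered \v{C}ech complex of this
cover computes $H^{*}(X;\ZZ/2)$. The class $w$ is represented by the cocycle with
$w_{\alpha\beta}(x)=1$ exactly when $x_{\alpha}\neq x_{\beta}$.
\end{para}

\begin{lemma}\label{lw}
The class $w^{4}$ is nonzero.
\end{lemma}

\begin{proof}
Suppose that $w^{4}$ is the coboundary of $b$. For each four-element set
$S\subseteq\Gamma$, the locally constant function $b_{S}$ depends only on a finite
set $f(S)$ of coordinates. Since $|\Gamma|=\aleph_{4}$, Kuratowski's free set theorem
\cite{Ku} gives a five-element set $N$ with $\alpha\notin f(N\setminus\{\alpha\})$
for all $\alpha\in N$.

Sum the equation $(w^{4})_{N}=\sum_{\alpha\in N}b_{N\setminus\{\alpha\}}$ over the
sixteen points of $X$ with support exactly $N$. The left side is nonzero only at
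the point with alternating signs, so it sums to $1$. Each term on the right is
unchanged on reversing the sign of $x_{\alpha}$, so it sums to $0$.
\end{proof}

\begin{para}{The derivator}
Let $\Spf$ be the $\infty$-category of finite spectra. For a finite poset $I$, an
object of $\DD(I)$ is a pair $(E,\kappa)$. Here $E$ is a locally constant,
compactly supported function from $\widetilde X$ to the objects of
$\ho((\Spf)^{I})$, and $\kappa$ is a locally constant family of maps
$\kappa_{x}\colon E(-x)\to E(x)$ with
\[
\kappa_{x}\kappa_{-x}=-1 .
\]
Morphisms are locally constant families of maps which commute with $\kappa$.

Over a compact open $U\subseteq X$ the double cover has a section. Restriction to
it identifies the objects supported in $U$ with locally constant families on $U$,
naturally in $I$. So $\DD$ is a filtered colimit, along exact morphisms, of finite
products of copies of the derivator of $\Spf$. The axioms for finite posets pass to
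such colimits. Thus $\DD$ is a stable derivator on finite posets, of cardinality
$\aleph_{4}$.
\end{para}

\begin{theorem}\label{tcounter}
The base $\DD(e)$ has no model. Consequently the deep triangulated category
$\widehat\DD$ has no model.
\end{theorem}

\begin{proof}
Call an object \emph{spherical on $U$} if its values are isomorphic to the sphere
spectrum $\Sph$ over $U$, and are zero elsewhere. Such objects define a gerbe on $X$
with band $\{\pm1\}$. On $U_{\alpha}$ we have the object $E_{\alpha}$ with constant
value $\Sph$ and $\kappa_{x}=x_{\alpha}$. An isomorphism
$E_{\alpha}\cong E_{\beta}$ over $U_{\alpha}\cap U_{\beta}$ is given by $1$ where
$x_{\alpha}=x_{\beta}$, and by $x_{\alpha}$ elsewhere. The resulting $2$-cocycle is
$-1$ exactly where $x_{\alpha}\neq x_{\beta}\neq x_{\gamma}$. So the gerbe has class
$w^{2}$.

Suppose that $\cC$ is a model. For compact open $U$, let $\cC(U)$ be the full
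subcategory of objects supported in $U$. If $U'\subseteq U$, then
$\cC(U)\simeq\cC(U')\times\cC(U\setminus U')$. The right adjoints of the inclusions
therefore make $\cC(-)$ a presheaf of stable $\infty$-categories, each of whose
stalks has homotopy category $\ho\Spf$.

Let $\cG(U)$ be the space of objects of $\cC(U)$ which are spherical on $U$. Every
stable $\infty$-category is canonically a module over $\Spf$, so the group
$G=BGL_{1}(\Sph)$ acts on the presheaf $\cG$.

Let $E$ be a point of a stalk $\cG_{x}$. This space is connected, with
$\pi_{1}=\{\pm1\}$ and $\pi_{2}=\ZZ/2$. The orbit map $G\to\cG_{x}$ is bijective on
$\pi_{1}$, and on $\pi_{2}$ it takes the Hopf map $\eta$ to $\eta\wedge E$. Twice the
identity of $\Sph/2$ factors through $\eta$, so twice the identity of $E/2$ factors
through $\eta\wedge E$. It is nonzero, because this is so in $\ho\Spf$ (an argument
used in \cite{Sc}). Hence the orbit map is bijective on $\pi_{2}$ as well.

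It follows that the sheaf associated to $\tau_{\leq2}\cG$ is a torsor under the
constant sheaf on $\tau_{\leq2}G$, and its $1$-truncation is the gerbe above. So
$w^{2}$ lifts along the first map in the fiber sequence
\[
B\tau_{\leq2}G\to K(\ZZ/2,2)\to K(\ZZ/2,4).
\]
The $J$-homomorphism $BO\to G$ is an infinite loop map which is bijective on
$\pi_{1}$ and $\pi_{2}$, and $\eta$ acts nontrivially on $\pi_{1}ko$. So the second
map is $\operatorname{Sq}^{2}$. Therefore $w^{4}=\operatorname{Sq}^{2}(w^{2})=0$,
contradicting Lemma \ref{lw}.
\end{proof}

\begin{thebibliography}{HNP}

\bibitem[Ao]{Ao} K.~Aoki, \emph{On cohomology of locally profinite sets}, preprint, 2024.

\bibitem[Ar]{Ar} K.~Arlin, \emph{On the $\infty$-categorical Whitehead theorem and the
embedding of quasicategories in prederivators}, Homology Homotopy Appl.\ \textbf{22} (2020).

\bibitem[BD]{BD} H.-J.~Baues and W.~Dreckmann, \emph{The cohomology of homotopy categories
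and the general linear group}, $K$-Theory \textbf{3} (1989).

\bibitem[BM]{BM} H.-J.~Baues and F.~Muro, \emph{Cohomologically triangulated categories I},
J.~$K$-Theory \textbf{1} (2008).

\bibitem[BW]{BW} H.-J.~Baues and G.~Wirsching, \emph{Cohomology of small categories},
J.~Pure Appl.\ Algebra \textbf{38} (1985).

\bibitem[BP1]{BP1} D.~Blanc and S.~Paoli, \emph{Comonad cohomology of track categories},
arXiv:1801.05065.

\bibitem[BP2]{BP2} D.~Blanc and S.~Paoli, \emph{A model for the Andr\'e--Quillen cohomology
of an $(\infty,1)$-category}, arXiv:2405.12674.

\bibitem[CNS]{CNS} A.~Canonaco, A.~Neeman and P.~Stellari, \emph{Metrics on triangulated
categories and their enhancements}, arXiv:2607.12865.

\bibitem[Co]{Co} A.~L.~S.~Corner, \emph{Endomorphism algebras of large modules with
distinguished submodules}, J.~Algebra \textbf{11} (1969).

\bibitem[DS]{DS} D.~Dugger and B.~Shipley, \emph{Postnikov extensions of ring spectra},
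Algebr.\ Geom.\ Topol.\ \textbf{6} (2006).

\bibitem[DK]{DK} W.~G.~Dwyer and D.~M.~Kan, \emph{Hochschild--Mitchell cohomology of
simplicial categories and the cohomology of simplicial diagrams of simplicial sets},
Indag.\ Math.\ \textbf{50} (1988).

\bibitem[DKS]{DKS} W.~G.~Dwyer, D.~M.~Kan and J.~H.~Smith, \emph{An obstruction theory for
simplicial categories}, Indag.\ Math.\ \textbf{48} (1986).

\bibitem[Fr]{Fr} P.~Freyd, \emph{Stable homotopy}, in Proc.\ Conf.\ Categorical Algebra
(La Jolla, 1965), Springer, 1966.

\bibitem[Gr]{Gr} M.~Groth, \emph{Derivators, pointed derivators and stable derivators},
Algebr.\ Geom.\ Topol.\ \textbf{13} (2013).

\bibitem[HNP]{HNP} Y.~Harpaz, J.~Nuiten and M.~Prasma, \emph{The abstract cotangent complex
and Quillen cohomology of enriched categories}, J.~Topol.\ \textbf{11} (2018).

\bibitem[He]{He} A.~Heller, \emph{Stable homotopy categories}, Bull.\ Amer.\ Math.\ Soc.\
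\textbf{74} (1968).

\bibitem[Ka]{Ka} D.~Kaledin, \emph{Enhancement for categories and homotopical algebra},
preprint, 2024.

\bibitem[Ke]{Ke} B.~Keller, \emph{Derived categories and universal problems},
Comm.\ Algebra \textbf{19} (1991).

\bibitem[Ku]{Ku} C.~Kuratowski, \emph{Sur une caract\'erisation des alephs},
Fund.\ Math.\ \textbf{38} (1951).

\bibitem[Li]{Li} T.~Y.~Lin, \emph{Duality and Eilenberg--Mac\,Lane spectra},
Proc.\ Amer.\ Math.\ Soc.\ \textbf{56} (1976).

\bibitem[LO]{LO} V.~A.~Lunts and D.~O.~Orlov, \emph{Uniqueness of enhancement for
triangulated categories}, J.~Amer.\ Math.\ Soc.\ \textbf{23} (2010).

\bibitem[Lu]{Lu} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Mu1]{Mu1} F.~Muro, \emph{The first obstructions to enhancing a triangulated
category}, Math.~Z.\ \textbf{296} (2020).

\bibitem[Mu2]{Mu2} F.~Muro, \emph{Enhanced finite triangulated categories},
J.~Inst.\ Math.\ Jussieu \textbf{21} (2022).

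\bibitem[MSS]{MSS} F.~Muro, S.~Schwede and N.~Strickland, \emph{Triangulated categories
without models}, Invent.\ Math.\ \textbf{170} (2007).

\bibitem[PP]{PP} I.~Patchkoria and P.~Pstr\c{a}gowski, \emph{Adams spectral sequences and
Franke's algebraicity conjecture}, preprint, 2021.

\bibitem[Re]{Re} O.~Renaudin, \emph{Plongement de certaines th\'eories homotopiques de
Quillen dans les d\'erivateurs}, J.~Pure Appl.\ Algebra \textbf{213} (2009).

\bibitem[RV]{RV} A.~Rizzardo and M.~Van den Bergh, \emph{A $k$-linear triangulated category
without an enhancement}, Ann.\ of Math.\ \textbf{191} (2020).

\bibitem[Sc]{Sc} S.~Schwede, \emph{The stable homotopy category has a unique model at the
prime $2$}, Adv.\ Math.\ \textbf{164} (2001).

\end{thebibliography}

\end{document}
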